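\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\let\div\undefined
\let\P\undefined
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\numberwithin{equation}{section}

\title{A power saving in the homogenization rate of the random G equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the G equation in a random environment with finite range of dependence homogenizes at the rate $\varepsilon^{1/2+\alpha}$, where $\alpha>0$ depends only on the dimension, provided the divergence of the drift is below a dimensional constant. Nothing is assumed about the limit shape. The proof also gives a power saving in the variance of first-passage percolation on $\Z^d$, in all directions, for weights bounded away from zero and infinity.
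\end{abstract}
\maketitle

\section{Introduction}
Fix $d\ge2$, a random vector field $V\colon\R^d\to\R^d$, and a Lipschitz function $u_0\colon\R^d\to\R$. We ask how quickly the viscosity solutions of the G equation
\begin{equation}\label{eq:G}
\begin{cases}
D_tu^\varepsilon-|D_xu^\varepsilon|+V(\varepsilon^{-1}x)\cdot D_xu^\varepsilon=0&\text{in }\R_{>0}\times\R^d\\
u^\varepsilon(0,\cdot)=u_0&\text{in }\R^d
\end{cases}
\end{equation}
approach, as $\varepsilon\to0^+$, the solution of an effective problem
\begin{equation}\label{eq:eff}
D_t\overline u=\overline H(D_x\overline u),\qquad\overline u(0,\cdot)=u_0.
\end{equation}
Equation~\eqref{eq:G} describes a front which advances at unit speed and is carried by the flow $V$. We allow $|V|>1$, so the Hamiltonian need not be coercive.

Cooperman~\cite{C2} proved that, in an environment with unit range of dependence, the error up to time $T$ is of order at most $(T\varepsilon)^{1/2}\log^2(T/\varepsilon)$, provided that $|\div V|$ is smaller than a negative power of $C(1+\|V\|_{C^{0,1}})$. He pointed out that a better exponent would require progress in first-passage percolation. We improve the exponent under a weaker hypothesis.

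\begin{mainthm}\label{thm:main}
There are constants $\alpha,c_0,C>0$, depending only on $d$, with the following property. Let $V$ be a bounded Lipschitz random vector field which is $\Z^d$-translation invariant and has unit range of dependence and zero mean drift. Suppose that $|\div V|\le c_0$ almost surely. Then there are a deterministic Hamiltonian $\overline H$ and a random variable $T_0\ge1$, with $\E[\exp(T_0^\alpha)]\le C$, such that
\[
|u^\varepsilon(t,x)-\overline u(t,x)|\le C(1+\|V\|_{C^{0,1}})^C\Lip(u_0)\,\varepsilon^{1/2+\alpha}\,T^{1/2-\alpha}
\]
whenever $T\ge\varepsilon T_0$ and $t,|x|\le T$.
\end{mainthm}

The same proof gives the corresponding progress in first-passage percolation.

\begin{maincor}\label{cor:fpp}
Give the edges of $\Z^d$ i.i.d.\ weights with values in a compact subset of $(0,\infty)$. Let $T$ be the passage time and $\mu$ the time constant. For a constant $C$ depending on the law and on $d$, and all $x\in\Z^d\setminus\{0\}$,
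\[
\E\left[\exp\left(\frac{|T(0,x)-\mu(x)|}{C|x|^{1/2-\alpha}}\right)\right]\le2.
\]
In particular, $\Var T(0,x)\le2C^2|x|^{1-2\alpha}$.
\end{maincor}

\subsection{How sharp is Theorem~\ref{thm:main}?}
Besides the rate, Theorem~\ref{thm:main} improves on~\cite{C2} in two ways. The allowed divergence does not depend on $\|V\|_{C^{0,1}}$. Also, $T_0$ has a stretched exponential tail, uniformly in $V$, where~\cite{C2} controls an exponential moment of $\log^{3/2}T_0$.

The hypothesis on the divergence is optimal up to the value of $c_0$. Take a smooth field $\Psi$ supported in $B_{1/10}$ with $\Psi(x)=2x/|x|$ on $\partial B_{1/20}$, and let $V=\sum_{k\in\Z^d}\pm\Psi(\cdot-k)$ with independent fair signs. Then $|\div V|\le C(d)$. A positive density of balls are traps, while motion along the planes $x_1\in\frac12+\Z$ is free. So for $u_0(x)=x_2$ the functions $u^\varepsilon$ have no locally uniform limit.

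Our $\alpha$ is very small and we do not claim that it is optimal. For a generic planar environment, KPZ scaling predicts the rate $\varepsilon^{2/3}$ up to logarithms, and this remains open. We also do not find the best $c_0$, and Corollary~\ref{cor:fpp} does not cover weights which accumulate at $0$ or $\infty$.

\subsection{Prior work}
Cardaliaguet--Nolen--Souganidis~\cite{CNS} treated periodic fields with small divergence, and Cardaliaguet--Souganidis~\cite{CS} proved homogenization for stationary ergodic divergence-free fields. Waiting times were estimated by Burago--Ivanov--Novikov~\cite{BIN} and Feldman~\cite{Feldman}. The rates of Cooperman~\cite{C1,C2} combine such estimates with percolation and with the martingale method of Armstrong--Cardaliaguet--Souganidis~\cite{ACS}. We borrow two devices from~\cite{C2}: a conditioning argument which bounds the flux through a closed surface, and the use of the Hobby--Rice theorem, following Alexander~\cite{Alexander}, to bound the bias. A weighted form of the first shows that the waiting time is bounded by a deterministic constant, so we need no percolation.

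In lattice first-passage percolation, Kesten~\cite{Kesten} bounded the variance by $C|x|$ and asked for a power saving. Benjamini--Kalai--Schramm~\cite{BKS} gained a factor $\log|x|$, and the nonrandom error is known to be $O((|x|\log|x|)^{1/2})$~\cite{DK,Tessera}. Power savings for rotationally invariant models were recently obtained by Basu--Sidoravicius--Sly~\cite{BSS} in the plane and by Armstrong--Bou-Rabee~\cite{AB1} in all dimensions. In a companion paper~\cite{AB2}, described in~\cite{AB1}, the latter authors treat lattice directions in which the time constant satisfies a nondegenerate curvature condition. They note that no such condition has been verified for any law, and that Kesten's question is open. Corollary~\ref{cor:fpp} answers it for weights in a compact subset of $(0,\infty)$.

Our outer induction (Sections~\ref{sec:fluc} and~\ref{sec:bias}) has the architecture of~\cite{AB1}: an exponential tail bound is made uniform by chaining, and is then improved by treating large deviations, typical fluctuations and the bias separately. Two ingredients are new.

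First, we replace curvature by a weight in the induction hypothesis, namely a small power of the volume of a Macbeath region~\cite{Macbeath} associated with the time constant. Directions in which a geodesic has little room then carry little noise.

Second, we replace hypercontractivity by a rigidity argument (Section~\ref{sec:directed}). If the Efron--Stein inequality is almost an equality, then the passage time is almost a sum of independent block contributions. We compare it with a translate whose block contributions are highly, but not perfectly, correlated with the original ones. High correlation lets the two optimal paths merge near both ends. They must then collect the same noise in between, which is a contradiction. The merging step separates paths by a difference of passage times, as in competing growth~\cite{HP}.

\subsection{Definitions, assumptions, and conventions}
The letters $C,c>0$ stand for constants which depend only on $d$ and may change at each occurrence. We write $\|V\|_{C^{0,1}}$ for a deterministic bound on $\|V\|_{L^\infty}+\Lip(V)$. Let $\mathcal G(U)$ be the $\sigma$-algebra generated by $V|_U$. Unit range of dependence means that $\mathcal G(U)$ and $\mathcal G(U')$ are independent if $\dist(U,U')\ge1$. Zero mean drift means that $\E\int_{[0,1]^d}V=0$.

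A Lipschitz path $X$ is \emph{controlled} if $|\dot X+V(X)|\le1$ almost everywhere. The \emph{reachable set} $\cR_t(a)$ consists of the endpoints of controlled paths of duration $t$ which start at $a$. With this sign convention, the control formula for~\eqref{eq:G} is
\begin{equation}\label{eq:control}
u^\varepsilon(t,x)=\max\left\{u_0(\varepsilon y)\mid y\in\cR_{t/\varepsilon}(x/\varepsilon)\right\}.
\end{equation}
The \emph{first passage time} is $\theta(a,b):=\inf\{t\ge0\mid b\in\cR_t(a)\}$. When it is finite it is attained, by compactness, and a minimizing path is a \emph{geodesic}. The \emph{increments} of a path $\gamma$ are the vectors $\gamma(t')-\gamma(t)$ with $t\le t'$.

\section{Waiting time estimates}
Let $\ell:=C_1(1+\|V\|_{C^{0,1}})$, where $C_1=C_1(d)$ is large. For $k\in\Z^d$, consider the probability density
\[
\pi(x):=(2\ell)^{-d}\exp\Big(-\ell^{-1}\sum_i|x_i-k_i|\Big).
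\]
We begin with a weighted version of the flux bound in~\cite{C2}.

\begin{lem}\label{lem:flux}
If $c_0$ is small and $C_1$ is large, then almost surely, for all $k$ and all compactly supported Lipschitz functions $\varphi\ge0$,
\[
\left|\int\pi\,V\cdot D\varphi\right|\le\frac12\int\pi\,|D\varphi|.
\]
\end{lem}
\begin{proof}
Put $\kappa:=c_0+C_1^{-1}$, so that $|\div(\pi V)|\le C\kappa\pi$. Let $O$ be a finite union of unit lattice cubes, and let
\[
X:=\int_O\div(\pi V)=\int_{\partial O}\pi\,V\cdot\nu.
\]
Then $X$ is $\mathcal G(\partial O)$-measurable. In the volume integral, the points within distance $2$ of $\partial O$ contribute at most $C\kappa\int_{\partial O}\pi$, and the remaining contribution is independent of $\mathcal G(\partial O)$. Conditioning on $\mathcal G(\partial O)$ gives $|X-\E X|\le C\kappa\int_{\partial O}\pi$ almost surely.

The field $\E V$ is periodic. Its flux through a unit face in the plane $x_i=s$ is a $c_0$-Lipschitz periodic function of $s$ with mean zero, so it is at most $c_0$ in absolute value. On each face, $\pi$ is constant up to a relative error $C/\ell$. Hence $|\E X|\le C\kappa\int_{\partial O}\pi$ too. Almost surely, then, $|X|\le C\kappa\int_{\partial O}\pi$ for all of the countably many choices of $O$ and $k$.

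Let $\varphi^\#$ equal the average of $\varphi$ on each unit lattice cube. We apply the last bound to the superlevel sets of $\varphi^\#$ and use the Poincar\'e inequality on pairs of adjacent cubes:
\[
\left|\int\varphi\div(\pi V)\right|\le C\kappa\int\pi|\varphi-\varphi^\#|+C\kappa\int_0^\infty\int_{\partial\{\varphi^\#>s\}}\pi\;\mathrm ds\le C\kappa\int\pi|D\varphi|.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:wait}
Under the hypotheses of Theorem~\ref{thm:main}, let $\Lambda:=C(1+\|V\|_{C^{0,1}})^2$ with $C$ large. Almost surely, $b\in\cR_t(a)$ whenever $|a-b|\le1$ and $t\ge\Lambda$. Consequently $\theta(a,b)\le\Lambda(1+|a-b|)$ for all $a,b$.
\end{prop}
\begin{proof}
Center $\pi$ at a lattice point nearest to $a$, and let $r:=c(1+\|V\|_{C^{0,1}})^{-2}$. A straight path of duration $r$ which ends at $b$ is controlled if its velocity lies in $B_{1/2}(-V(b))$. So there is an open ball $B\subseteq B_1(b)$ of radius $r/2$ from which $b$ can be reached in time exactly $r$. Let $m(t)$ be the $\pi$-measure of $\{x\mid\cR_t(x)\cap B\ne\emptyset\}$.

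Let $u$ solve~\eqref{eq:G} with $\varepsilon=1$ and initial data $\min(1,n\dist(\cdot,\R^d\setminus B))$. On bounded time intervals, $u$ is Lipschitz and compactly supported, and it satisfies the equation almost everywhere. By Lemma~\ref{lem:flux},
\[
\frac{\mathrm d}{\mathrm dt}\int\pi u\ge\frac12\int\pi|Du|\ge\frac1{C\ell}\int\pi\left|u-\int\pi u\right|.
\]
The last step is the $L^1$ Poincar\'e inequality for $\pi$, obtained by applying $\int|f-f(0)|e^{-|s|/\ell}\le\ell\int|f'|e^{-|s|/\ell}$ in each coordinate. Integrating in time and letting $n\to\infty$ in~\eqref{eq:control} gives
\[
m(t')-m(t)\ge\frac1{C\ell}\int_t^{t'}m(1-m)\qquad(t\le t').
\]
Since $m(0)\ge(r/C\ell)^d$, we have $m(t)>\frac12$ for all $t\ge C\ell\log(\ell/r)$. Thus, for $t\ge\Lambda/2$, the set $\{x\mid b\in\cR_t(x)\}$ has measure greater than $\frac12$. The same argument for $-V$ shows that $\cR_t(a)$ has measure greater than $\frac12$, so the two sets meet. The second claim follows by subdividing the segment from $a$ to $b$.
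\end{proof}

\section{A first rate for the passage time}\label{sec:crude}
Until Section~\ref{sec:homog}, we use only the following facts, in which $\Lambda\ge2$ is a constant.
\begin{itemize}
\item The environment is $\Z^d$-translation invariant and has unit range of dependence.
\item Controlled paths are $\Lambda$-Lipschitz and can be restricted and concatenated. Whether a path is controlled depends only on the environment along it.
\item Geodesics exist, and $\theta(a,b)\le\Lambda(1+|a-b|)$.
\end{itemize}
Moving an endpoint by a bounded distance changes $\theta$ by at most $C\Lambda$. So $\E\theta(0,\cdot)$ is subadditive up to $C\Lambda$, and the \emph{time constant} $g(u):=\lim_{n\to\infty}n^{-1}\E\theta(0,nu)$ exists. It is convex and positively homogeneous, with $\Lambda^{-1}|u|\le g(u)\le\Lambda|u|$. Set
\[
\xi(a,b):=\theta(a,b)-g(b-a),\qquad\text{so that}\qquad|\xi(a,b)|\le\L^{}\Lambda^2(1+g(b-a)),
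\]
and let $m(u)$ be a median of $\xi(0,u)$.

For closed $U\subseteq\R^d$, let $\theta_U(a,b)$ be the least cost of a chain from $a$ to $b$ made of controlled paths in $U$, which cost their duration, and jumps $y\to z$, which cost $\Lambda(1+|y-z|)$. Then $\theta_U$ is $\mathcal G(U)$-measurable and $\theta_U\ge\theta$, with equality at $(a,b)$ if some geodesic from $a$ to $b$ lies in $U$.

\begin{lem}\label{lem:double}
Let $U$ be a convex set containing all increments of a geodesic from $0$ to $x$. If $|\xi(a,a+u)-\xi(0,u)|\le\Delta$ for all $a\in(d+1)U$ and $u\in U$, then $|\xi(0,x)-2\xi(0,x/2)|\le C\Delta$.
\end{lem}
\begin{proof}
The Hobby--Rice theorem~\cite{HR} (see also~\cite{C2}) says that a continuous path in $\R^d$ can be cut into at most $d+1$ arcs, and the arcs divided into two groups, so that the groups have equal total displacement. Apply it to the geodesic. Translating the arcs of either group and placing them end to end shows that $\theta(0,x/2)$ is at most the duration of that group plus $C\Delta$. So $2\theta(0,x/2)\le\theta(0,x)+C\Delta$. Conversely, $\theta(0,x)\le\theta(0,x/2)+\theta(x/2,x)\le2\theta(0,x/2)+\Delta$.
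\end{proof}

The next bound is far from optimal. It serves to start the induction.

\begin{lem}\label{lem:crude}
If $t:=g(b-a)\ge C\Lambda^C$ and $E\ge t^{4/5}$, then $\P[|\xi(a,b)|>E]\le\exp(-Et^{-9/20})$.
\end{lem}
\begin{proof}
\textit{Step 1.} We claim that, for $t\ge\max(g(b-a),C\Lambda^C)$ and $E\ge t^{3/4}$,
\begin{equation}\label{eq:crude}
\P\big[|\theta(a,b)-\operatorname{median}\theta(a,b)|>E\big]\le t\exp\left(-\frac{E^3}{C\Lambda^{10}t^2}\right).
\end{equation}
We may assume $E\le2\Lambda^2t$. Let $r:=\lceil C\Lambda^5t/E\rceil$. For $o\in\{0,\dots,r-1\}$, let $U_o:=(o,\dots,o)+r\Z^d+[1,r-1]^d$ and $\theta_o:=\theta_{U_o}(a,b)$. Cut a geodesic into at most $C\Lambda^2t$ pieces of duration at most $1$. Each piece lies in $U_o$ for all but $C\Lambda$ values of $o$, and can otherwise be replaced by a jump of cost $2\Lambda^2$. Averaging over $o$ gives $\theta\le\min_o\theta_o\le\theta+E/4$. By translation invariance, the medians of the $\theta_o$ differ by at most $C\Lambda r\le E/8$.

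We use the following consequence of Talagrand's inequality~\cite[Theorem 4.1.1]{Tal}. Let $Z$ be a function of independent variables. Suppose that each configuration has a set of at most $n$ coordinates such that any change which affects only $k$ of these coordinates increases $Z$ by at most $kb_0$. Then $Z$ differs from its median by more than $v$ with probability at most $4\exp(-v^2/4nb_0^2)$.

The cubes of $U_o$ are independent, and an optimal chain uses at most $n=C\Lambda^3t/r$ of them. A modified cube can be bypassed by jumping from the first visit to the last, at cost $b_0=C\Lambda r$. Taking $v=E/8$ and a union bound over $o$ proves~\eqref{eq:crude}.

\textit{Step 2.} Translating the environment, we may assume $(a,b)=(0,x)$. Let $U$ be the ball of radius $4\Lambda^3t$ about the origin. By~\eqref{eq:crude} and a union bound over lattice points, the following holds with positive probability: the hypothesis of Lemma~\ref{lem:double} is satisfied with $\Delta=t^{0.76}$, and $\xi(0,x)$ and $\xi(0,x/2)$ are within $\Delta$ of their medians. So $|m(x)-2m(x/2)|\le Ct^{0.76}$. Also $2^{-k}m(2^kx)\to0$, by~\eqref{eq:crude} and the definition of $g$. Summing over the scales $2^kx$ gives $|m(x)|\le Ct^{0.76}$, and the lemma follows from~\eqref{eq:crude}.
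\end{proof}

\section{Random fluctuations in a directed model}\label{sec:directed}
This section is independent of the others, and its notation is local. Let $\Gamma:=\Z^{d-1}$, let $e$ be its first basis vector, and let $\cB_R:=\{y\in\Gamma\mid|y|\le R\}$. A path in $\Gamma$ which moves from $y$ to $z$ at step $j\in\{1,\dots,N\}$ pays $L(z-y)+\omega_j(y,z)$. Here $L$ is deterministic, and $\omega_1,\dots,\omega_N$ are independent random arrays with values in a finite subset of $[-1,1]$. Two steps $(y,z)$ and $(y',z')$ are \emph{separated} if
\[
L(z'-y)+L(z-y')>L(z-y)+L(z'-y')+5.
\]
We assume the following, for some $P\ge N$.
\begin{enumerate}
\item[(D1)] $|y|/P-1\le L(y)\le P(1+|y|)$ for all $y$.
\item[(D2)] The shift $(\tau\omega_j)(y,z):=\omega_j(y+e,z+e)$ preserves the law of $\omega_j$, and, for all $j,y,z$,
\[
\P\big[|\tau\omega_j(y,z)-\omega_j(y,z)|>1/N\big]\le\exp(-\log^3P).
\]
\item[(D3)] If every step in $\mathcal A\subseteq\Gamma^2$ is separated from every step in $\mathcal A'\subseteq\Gamma^2$, then $\omega_j|_{\mathcal A}$ and $\omega_j|_{\mathcal A'}$ are independent.
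\end{enumerate}
For an interval $I$ of steps, let $G_I(y,z)$ be the least cost of a path from $y$ to $z$ during $I$.

\begin{thm}\label{thm:directed}
There are absolute constants $\delta_0,C_0>0$ such that, if $P\ge C$, if $M\ge\log^{C_0}P$ is a power of $3$, and if $N=M^K$, then $F:=G_{[1,N]}(0,0)$ satisfies
\[
\P\left[|F-\E F|>v\sqrt{(1-\delta_0)^KN}\right]\le2e^{1-v}\qquad\text{for all }v>0.
\]
\end{thm}

\subsection{The induction on scales}
A \emph{datum of radius $R$} is a function $A\colon\Gamma\to\R\cup\{\infty\}$ which is finite somewhere and infinite outside $\cB_R$. For data $A,B$, put
\[
\langle A,I,B\rangle:=\min_{y,z}\big(A(y)+G_I(y,z)+B(z)\big).
\]
Let $R\ge1$. By (D1), optimal paths between points of $\cB_R$ stay in $\cB_{P^4R}$. Also by (D1), steps within $\cB_R$ are separated from steps within $\cB_R+ze$ if $|z|\ge P^3R$. Every value which we consider thus depends on finitely many finite-valued variables, so no question of measurability arises.

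Let $R_k:=P^{20(K-k)}$ and $Q_k:=((1-\delta_0)M)^k$. Note that $\log R_k\le20\log^2P$. We prove by induction on $k\le K$ that, if $I$ has at most $M^k$ steps and $A,B$ have radius $R_k$, then $F=\langle A,I,B\rangle$ satisfies
\begin{equation}\label{eq:level}
\Var F\le Q_k\qquad\text{and}\qquad\log\E e^{\lambda(F-\E F)}\le\lambda^2Q_k\quad\text{for }|\lambda|\le Q_k^{-1/2}.
\end{equation}
The case $k=K$ gives the theorem. For $k=0$, the value $F$ lies within $1$ of a constant, and~\eqref{eq:level} is Hoeffding's lemma.

Assume~\eqref{eq:level} at level $k$, and write $Q:=Q_k$ and $R:=R_{k+1}$. Cut an interval of at most $M^{k+1}$ steps into $M$ consecutive \emph{blocks}, possibly empty, of at most $M^k$ steps. Let $F$ be a value with data of radius $P^{16}R$, over an interval covered by $n$ blocks. Conditionally on all blocks but one, $F$ is a value to which~\eqref{eq:level} applies. Revealing the blocks in order and using Jensen's inequality, we get $\log\E e^{\lambda(F-\E F)}\le n\lambda^2Q$ for $|\lambda|\le Q^{-1/2}$. Hence
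\begin{equation}\label{eq:blocks}
\P\big[|F-\E F|>v\sqrt{nQ}\big]\le2e^{1-v}.
\end{equation}
If $|\lambda|\le Q_{k+1}^{-1/2}$, then $\lambda^2Q\le2/M$ is small. In this range, Taylor expansion and the two bounds in~\eqref{eq:level} improve the contribution of each block to $\frac12\lambda^2Q+C|\lambda|^3Q^{3/2}\le0.6\lambda^2Q$. This proves the second bound in~\eqref{eq:level} at level $k+1$. It remains to prove the first.

\subsection{Merging two initial data}
For an interval $J$ of $|J|$ blocks, let
\[
s_J:=\sqrt{|J|Q},\qquad\Delta_J:=s_J\log^3P.
\]
Let $f$ be a function of the noise in $J$ such that
\begin{equation}\label{eq:spread}
\P[|f-c|\le s_J/10]\le\tfrac12\qquad\text{for all }c\in\R.
\end{equation}
All data in this subsection have radius $P^9R$. Say that $B$ \emph{fits} $A$ if $\P[|\langle A,J,B\rangle-f-c|>s_J/30]\le\frac1{20}$ for some $c\in\R$. Let $A_j(z)$ be the least cost, including the initial datum $A$, of reaching $z$ after step $j\in J$. At the start of $J$ this is $A$ itself, and at the end of $J$ we denote it by $A_J$.

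The next lemma says that two problems which see the same fluctuation $f$ can be given a common initial datum.

\begin{lem}\label{lem:merge}
Given $A$ and $A'$, there are a number $a$ and an event of probability at least $1-1/P$ on which $\widehat A:=\max(A_J,A_J'+a)$ satisfies
\begin{align*}
\big|\min(\widehat A+B)-\langle A,J,B\rangle\big|&\le17\Delta_J&&\text{for every $B$ which fits $A$,}\\
\big|\min(\widehat A+B')-\langle A',J,B'\rangle-a\big|&\le17\Delta_J&&\text{for every $B'$ which fits $A'$.}
\end{align*}
\end{lem}
\begin{proof}
Write $\Delta:=\Delta_J$, denote expectations by bars, and put $\kappa_j:=\overline A_j-\overline A{}'_j$. Let $\Omega$ be the event that $|A_j-\overline A_j|\le\Delta$ and $|A_j'-\overline A{}_j'|\le\Delta$ on $\cB_{P^{13}R}$ for all $j\in J$. By~\eqref{eq:blocks} and a union bound, $\P[\Omega]\ge1-1/P$.

Let $a(B)$ be the largest value of $\kappa_J$ among the points at which $\overline A_J+B$ is within $2\Delta$ of its minimum. Let $a'(B')$ be the smallest value of $\kappa_J$ among the points at which $\overline A{}'_J+B'$ is within $2\Delta$ of its minimum. We claim that
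\begin{equation}\label{eq:gauge}
a'(B')\le a(B)+13\Delta\qquad\text{if $B$ fits $A$ and $B'$ fits $A'$.}
\end{equation}
Suppose not. Call a step $(y,z)$ at time $j$ \emph{red} if
\[
\overline A_{j-1}(y)+L(z-y)\le\overline A_j(z)+2\Delta+1\qquad\text{and}\qquad\kappa_j(z)\le a(B)+4\Delta.
\]
Call it \emph{blue} if the first inequality holds with $A'$ in place of $A$, and $\kappa_j(z)\ge a'(B')-4\Delta$. These colors are deterministic.

On $\Omega$, an optimal path for $\langle A,J,B\rangle$ is red. Indeed, the first condition follows from optimality. For the second, $A_j-A_j'$ is nondecreasing along the path, since a path from $A'$ can follow it, and $\kappa_J\le a(B)$ at its endpoint. Likewise, on $\Omega$, an optimal path for $\langle A',J,B'\rangle$ is blue.

Let $(y,z)$ be red and $(y',z')$ blue at the same time $j$. We always have $\overline A_j(z')\le\overline A_{j-1}(y)+L(z'-y)+1$ and $\overline A{}'_j(z)\le\overline A{}'_{j-1}(y')+L(z-y')+1$. Combining these with the definitions of the colors,
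\[
L(z'-y)+L(z-y')-L(z-y)-L(z'-y')\ge\kappa_j(z')-\kappa_j(z)-4\Delta-4>\Delta-4>5.
\]
So red steps are separated from blue steps. Let $X$ be $\langle A,J,B\rangle$ computed over red paths only, and $X'$ be $\langle A',J,B'\rangle$ computed over blue paths only. By (D3), they are independent. For suitable constants $c$ and $c'$, with probability at least $0.85$ both $|X-f-c|$ and $|X'-f-c'|$ are at most $s_J/30$. By independence, $X$ lies within $s_J/15$ of some constant with probability at least $0.85$. So $f$ lies within $s_J/10$ of a constant with probability at least $0.7$, contrary to~\eqref{eq:spread}. This proves~\eqref{eq:gauge}.

Let $a$ be the least value of $a(B)$ over all $B$ which fit $A$, or the maximum of $\kappa_J$ on $\cB_{P^9R}$ if there are none. Work on $\Omega$. If $B$ fits $A$, then at a point which attains $a(B)\ge a$ we have $\widehat A\le\overline A_J+\Delta$. Hence $\min(\widehat A+B)\le\langle A,J,B\rangle+4\Delta$. If $B'$ fits $A'$, then at a point which attains $a'(B')\le a+13\Delta$ we have $\widehat A\le\overline A{}'_J+a+14\Delta$. Hence $\min(\widehat A+B')\le\langle A',J,B'\rangle+a+17\Delta$. The lower bounds follow from the definition of $\widehat A$.
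\end{proof}

The hypotheses are invariant under reversal of time, so the lemma also merges two terminal data.

\subsection{The variance bound}
We fix a small absolute constant $\delta$, then $\delta_0\ll\delta^2$, then $C_0$. Suppose, for a contradiction, that a value $F$ over our $M$ blocks, with data of radius $R$, has $\Var F>(1-\delta_0)MQ$. Until further notice, a quantity defined for each block $i$ is extended to sets of blocks by averaging.

\textit{Step 1: $F$ is almost additive.} Let $F=\sum_ZF_Z$ be the Hoeffding decomposition, indexed by sets $Z$ of blocks. Put $f_i:=F_{\{i\}}$ and $b_i:=1-\|f_i\|_2^2/Q$. The sum $\sum_{Z\ni i}\|F_Z\|_2^2$ is the expected variance of $F$ given the blocks other than $i$, so it is at most $Q$. Therefore
\[
\sum_{Z\ni i,\,|Z|\ge2}\|F_Z\|_2^2\le b_iQ\qquad\text{and}\qquad\Var F\le\sum_i\left(1-\frac{b_i}2\right)Q.
\]
So the average of the $b_i$ is at most $2\delta_0$. For a set $J$ of blocks, let $f_J$ denote the \emph{sum} $\sum_{i\in J}f_i$, and let $F^J$ be the expectation of $F$ given the blocks outside $J$. Then
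\begin{equation}\label{eq:linear}
\|F-F^J-f_J\|_2^2\le b_Js_J^2.
\end{equation}
By~\eqref{eq:level} and Jensen's inequality, we also have $\|f_i\|_3\le C\sqrt Q$.

\textit{Step 2: choice of a translation.} For $z\in\Z$ and $n\ge0$, let
\[
\rho_i(z):=Q^{-1}\|f_i\circ\tau^z-f_i\|_2^2\le4,\qquad\rho_i^*(n):=\max_{|z|\le2^n}\rho_i(z).
\]
The function $\sqrt{\rho_i}$ is even and subadditive, so $\rho_i^*(n+1)\le4\rho_i^*(n)$. By (D2) and a union bound over the steps within $\cB_{R_0}$, we have $|F\circ\tau-F|\le1$ outside an event of probability $N^{-2}$. Since $|F\circ\tau-F|\le2N$ always, $\sum_i\rho_i^*(0)\le\|F\circ\tau-F\|_2^2\le5$. On the other hand, let $n_1\le C\log^2P$ be least with $2^{n_1}\ge P^7R$. By (D3), $f_i$ is independent of its shift by $2^{n_1}$, so $\rho_i^*(n_1)\ge2(1-b_i)$.

We look for an interval whose thirds decorrelate at the same spatial scale. Consider the probability vectors
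\[
\mu_i:=\tfrac14\big(\rho_i^*(0),\ \rho_i^*(1)-\rho_i^*(0),\ \dots,\ \rho_i^*(n_1)-\rho_i^*(n_1-1),\ 4-\rho_i^*(n_1)\big).
\]
Divide the $M$ blocks into thirds repeatedly, for $\lceil\delta_0^{-1}\log(n_1+2)\rceil$ generations. Let $n_0$ be the least power of $3$ above $\log^7P$. If $C_0$ is large, all the resulting intervals have at least $n_0^3$ blocks.

In each generation, the average relative entropy of $\mu_{\rm child}$ with respect to $\mu_{\rm parent}$ equals the decrease in average entropy. The total decrease is at most $\log(n_1+2)$, so in some generation it is at most $\delta_0$. In that generation there is a parent $I$, with children $I_1,I_2,I_3$ in order, for which $b_I$ plus the average relative entropy of the children is at most $3\delta_0$. By Pinsker's inequality, $|\rho^*_{I_2}(n)-\rho_I^*(n)|\le20\sqrt{\delta_0}\le\delta/2$ for all $n\le n_1$.

We have $\rho_I^*(0)<\delta<\rho^*_I(n_1)$. Let $n$ be least with $\rho_I^*(n)\ge\delta$. Then $\rho^*_{I_2}(n)\ge\delta/2$ and $\rho_I^*(n+1)\le16\delta$. If $z_i$ attains $\rho_i^*(n)$, then $\rho_i^*(n)\le2\rho_i(z)+2\rho_i(z+z_i)$ for all $z$. Averaging over $|z|\le2^n$ shows that $\rho_i^*(n)$ is at most $8$ times the average of $\rho_i$ over $|z|\le2^{n+1}$. So there is $z$ with $|z|\le2^{n+1}\le P^8R$ such that
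\[
\rho_{I_2}(z)\ge\delta/16,\qquad\rho_{I_1}(z),\,\rho_{I_3}(z)\le48\delta,\qquad b_{I_1},\,b_{I_2},\,b_{I_3}\le9\delta_0.
\]
By averaging, there are intervals $J_1\subseteq I_1$ of $n_0$ blocks and $J_3\subseteq I_3$ of $n_0^2$ blocks such that $b_J+\rho_J(z)\le50\delta$ for $J=J_1,J_3$.

Let $F':=F\circ\tau^z$. This is the value, for the same noise, with both data translated by $ze$. For $J=J_1,J_3$, the bound~\eqref{eq:linear} gives
\begin{equation}\label{eq:both}
\|F-F^J-f_J\|_2^2+\|F'-(F')^J-f_J\|_2^2\le C\delta s_J^2,
\end{equation}
where, for the rest of this section, $C$ is absolute. By the Berry--Esseen theorem, $f_J$ satisfies~\eqref{eq:spread}.

\textit{Step 3: merging at both ends.} The optimal paths of $F$ and $F'$ lie in $\cB_{P^9R}$. So, without changing $F$ or $F'$, we can require all paths to lie in this set at the endpoints of $J_1$ and $J_3$. Write $F=\langle A,J_1,B\rangle$ and $F'=\langle A',J_1,B'\rangle$, where $A,A'$ depend on the noise before $J_1$ and $B,B'$ on the noise after $J_1$. By~\eqref{eq:both} and Markov's inequality, with probability at least $1-C\delta$, the datum $B$ fits $A$ and $B'$ fits $A'$, for $f=f_{J_1}$.

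Apply Lemma~\ref{lem:merge}. It gives a number $a_1$, depending only on the noise before $J_1$, such that the values $\widehat F:=\min(\widehat A+B)$ and $\widehat F':=\min(\widehat A+B')$ satisfy
\[
|\widehat F-F|,\ |\widehat F'-F'-a_1|\le17\Delta_{J_1}
\]
with probability at least $1-C\delta$.

Now $\widehat F$ and $\widehat F'$ are values over $J_3$ with the \emph{same} initial datum, and with terminal data which depend only on the noise after $J_3$. Moreover $\Delta_{J_1}/s_{J_3}\le\log^{-1/2}P$ is small. So~\eqref{eq:both} shows that, with probability at least $1-C\delta$, the common initial datum fits both terminal data, for $f=f_{J_3}$.

Apply the time-reversed lemma. It gives a number $a_3$, depending only on the noise after $J_3$, such that $\widehat F$ and $\widehat F'+a_3$ are both within $17\Delta_{J_3}$ of one and the same value. Altogether, for $\delta$ small,
\begin{equation}\label{eq:merged}
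\P\big[|F-F'-a_1-a_3|\le68\Delta_{J_3}\big]\ge1-C\delta\ge\tfrac12.
\end{equation}

\textit{Step 4: the contradiction.} Let $Y:=f_{I_2}-f_{I_2}\circ\tau^z$ and $s_*:=\frac14\sqrt\delta\,s_{I_2}\le\|Y\|_2$. By the Berry--Esseen theorem, $\P[|Y-c|\le s_*/5]\le\frac15$ for all $c$, provided $P$ is large. By~\eqref{eq:linear}, we can write $F-F'-a_1-a_3$ as the sum of $Y$, a variable independent of $Y$, and a remainder of $L^2$ norm at most $6\sqrt{\delta_0}\,s_{I_2}$. As $\delta_0\ll\delta$, the remainder exceeds $s_*/10$ in absolute value with probability at most $\frac1{10}$. Finally, $68\Delta_{J_3}\le s_*/10$, because $\Delta_{J_3}/s_{I_2}\le\log^{-1/2}P$. So the probability in~\eqref{eq:merged} is at most $\frac3{10}$. This contradiction completes the induction and proves Theorem~\ref{thm:directed}.\qed

\section{Random fluctuations in first-passage time}\label{sec:fluc}
We return to the setting of Section~\ref{sec:crude}. This section and the next prove the following estimate.

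\begin{thm}\label{thm:rate}
There is $\alpha=\alpha(d)>0$ such that, for all $a,b\in\R^d$ and $v>0$,
\[
\P\left[|\xi(a,b)|>v\,C\Lambda^C(1+|b-a|)^{1/2-3\alpha}\right]\le e^{1-v}.
\]
\end{thm}

To obtain a power from Theorem~\ref{thm:directed}, we must apply it at every scale with a \emph{bounded} value of $P$. The following geometry makes this possible.

\subsection{Lenses}
The \emph{lens} from $a$ to $b$ with slack $E>0$, and its centered version, are
\[
R(a,b,E):=\{q\mid g(q-a)+g(b-q)\le g(b-a)+E\},\qquad W(u,E):=R(0,u,E)-u/2.
\]
The set $W(u,E)$ is a symmetric convex body which contains $u/2$. It contains the ball of radius $E/2\Lambda$ and lies in the ball of radius $\Lambda(g(u)+E)$. Clearly $W(\lambda u,\lambda E)=\lambda W(u,E)$ for $\lambda>0$. A \emph{supporting form at $u$} is a linear form $p\le g$ with $p(u)=g(u)$. Given one, the function $D:=g-p$ is nonnegative, convex and homogeneous, and $R(0,u,E)=\{q\mid D(q)+D(u-q)\le E\}$.

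\begin{lem}\label{lem:lens}\leavevmode
\begin{enumerate}
\item[(a)] If $v\in R(0,u,E')$, where $E'\ge0$, then $R(0,v,E)\subseteq R(0,u,E+E')$ and $W(v,E)\subseteq W(u,E+E')$. For $\lambda\ge1$, we have $W(u/\lambda,E)\subseteq W(u,E)$ and $W(u,\lambda E)\subseteq\lambda W(u,E)$.
\item[(b)] If $w\in\mu W(u,E)$ and $\mu\le1$, then $g(u+w)+g(u-w)\le2g(u)+\mu E$, and
\[
\tfrac14W(u,E)\subseteq W(u+w,E)\subseteq2W(u,E).
\]
\item[(c)] If $|\xi(a,b)|$, $|\xi(a,q)|$ and $|\xi(q,b)|$ are at most $E/4$ for all $q\in R(a,b,E)$, then every geodesic from $a$ to $b$ lies in $R(a,b,E)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The first inclusion is the triangle inequality for $g$, and the second follows since $W=\frac12(R-R)$. Taking $v=u/\lambda$ and $E'=0$, and then scaling, gives the rest.

(b) The inequality says that $w\in W(2u,\mu E)$, and this set contains $W(\mu u,\mu E)$. In particular $u+w\in R(0,2u,E)$, so (a) gives the right inclusion. For the left one, take a supporting form at $u$, so that $D\le E$ on $u/2+W(u,E)$. If $w'\in\frac12W(u,E)$, then $D(\frac12(u+w)\pm w')\le E$. Hence $w'\in W(u+w,2E)\subseteq2W(u+w,E)$.

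(c) At a point $q$ where a geodesic meets $\partial R(a,b,E)$, we would have $E=\xi(a,b)-\xi(a,q)-\xi(q,b)\le\frac34E$.
\end{proof}

\subsection{The induction hypothesis}
Let $\eta>0$ be small, to be chosen in terms of $d$, and put $\beta:=2d\eta$. Until the proof of Theorem~\ref{thm:rate}, the constants $C,c$ do not depend on $\eta$. For $A>0$ and an auxiliary $\kappa\in(0,1)$, let
\[
\Theta(u,E):=A\left((1+g(u))^{1/2-\beta}+\kappa(1+g(u))^{4/5}\right)|W(u,E)|^\eta,
\]
where $|\cdot|$ is volume. Let $\mathsf H(A)$ be the statement that
\begin{equation}\label{eq:H}
\P[|\xi(a,b)|>E]\le\exp\left(1-\frac E{\Theta(b-a,E)}\right)\qquad\text{for all }a,b\in\R^d\text{ and }E>0.
\end{equation}
By Lemma~\ref{lem:lens}(a),
\begin{equation}\label{eq:growth}
\Theta(u,E)\le\Theta(u,\lambda E)\le\lambda^{d\eta}\Theta(u,E)\qquad(\lambda\ge1).
\end{equation}
So $E/\Theta(u,E)$ increases continuously from $0$ to $\infty$. Let $\sigma(u)$ be the value of $E$ at which it equals $1$. Since $\Theta(2u,2E)\le2^{9/10}\Theta(u,E)$, we have $\sigma(2u)\le2^{9/10}\sigma(u)$. Moreover,
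\begin{equation}\label{eq:sigma}
\sigma(u)\le E\le2s\,\sigma(u)\qquad\text{if }s=E/\Theta(u,E)\in[1,\exp(\eta^{-1/2})].
\end{equation}
For $A\ge2\Lambda$ and $E\ge1$,
\begin{equation}\label{eq:floor}
\Theta(u,E),\ \sigma(u)\ge\frac A{2\Lambda}(1+g(u))^{12/25}.
\end{equation}

By Lemma~\ref{lem:crude} and the deterministic bound on $\xi$, the statement $\mathsf H(A)$ holds for some finite $A$. This is the only purpose of $\kappa$. We will show that
\begin{equation}\label{eq:step}
\mathsf H(A)\ \Longrightarrow\ \mathsf H(A/2)\qquad\text{for }A\ge A_0:=C(\eta)\Lambda^C,
\end{equation}
where $A_0$ does not depend on $\kappa$. From now on we assume $\mathsf H(A)$ with $A\ge A_0$. All our assumptions survive a translation of the environment, so it suffices to improve~\eqref{eq:H} for $a=0$.

\subsection{Uniform bounds}
Call $(x,E)$ \emph{admissible} if $\sigma(x)\le E\le g(x)^{9/10}$. For such a pair, write
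\[
t:=g(x),\qquad s:=E/\Theta(x,E),\qquad W:=W(x,E),\qquad U:=R(0,x,E)\subseteq2W.
\]
Let $p$ be a supporting form at $x$, and $D:=g-p$. By~\eqref{eq:floor}, we can choose $A_0$ so that $E$ and $t/E$ exceed any given quantity of the form $C(\eta)\Lambda^C$. We use this without further comment.

For $\lambda\ge2$, let
\[
\cP_\lambda:=\{(a,b)\mid a\in\lambda W,\ b-a\in\lambda U\}.
\]
If $u\in\lambda U$, then
\[
D(u)\le\lambda E,\qquad g(u)\le2\lambda t,\qquad R(0,u,E)\subseteq2\lambda U,\qquad W(u,E)\subseteq2\lambda W.
\]
We measure the thickness of a lens by
\[
r(u):=\max\{r\mid rW\subseteq W(u,E)\},
\]
a positive continuous function of $u$. For $u\in\lambda U$ we have $r(u)\le2\lambda$ and $|W(u,E)|\le C_\lambda r(u)|W|$. To see the latter, use John's theorem to make $W$ comparable to the unit ball; then $W(u,E)$ lies in a slab of width $Cr(u)$.

In the next two lemmas, $\lambda$ is bounded in terms of $d$, and $\mu,h,\nu\in(0,1]$ are bounded below in terms of $\eta$.

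\begin{lem}\label{lem:chain}
Suppose that $X:=\mu s\,h^{\beta-1/2}\nu^{-\eta}\ge C/\eta$. Outside an event of probability $C(\mu\nu)^{-2d}e^{-cX}$, we have $|\xi(a,b)|\le\mu E$ for all $(a,b)\in\cP_\lambda$ with $g(b-a)\le2\lambda ht$ and $r(b-a)\le2\lambda\nu$.
\end{lem}
\begin{proof}
Let $\mu':=c\mu$ and $\nu_i:=2^{-i}\nu$, and let $k_0$ satisfy $2^{k_0}\le ht<2^{k_0+1}$. For $i\ge0$ and $k\ge1$, fix a net $\mathcal N_{i,k}$ of $CW$ with mesh $\mu'\nu_i2^{-k}$, in the norm whose unit ball is $W$, and with at most $C(2^{i+k}/\mu\nu)^d$ points.

Take a pair $(a,b)$ as in the statement. Let $u:=b-a$, and choose $i\ge0$ with $\nu_i\le r(u)\le2\lambda\nu_i$. For $1\le k\le k_0$ and $\vartheta\in\{\pm2^{-k},1\pm2^{-k}\}$, let $q_\vartheta$ be a point of $\mathcal N_{i,k}$ nearest to $a+\vartheta u$. Consider the three increasing sequences of parameters
\[
-\tfrac12,\dots,-2^{-k_0};\qquad2^{-k_0},\dots,\tfrac12,\dots,1-2^{-k_0};\qquad1+2^{-k_0},\dots,\tfrac32.
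\]
A \emph{link} is a pair $(q_\vartheta,q_{\vartheta'})$ for consecutive terms $\vartheta<\vartheta'$ of one sequence, and it has \emph{generation} $k$ if $\vartheta'-\vartheta=2^{-k}$. We also count $(q_{-1/2},q_{3/2})$ as a link of generation $1$.

The displacement of a link of generation $k$ is $v=(\vartheta'-\vartheta)(u+w)$ with $w\in3\mu'W(u,E)$. Let $p_u$ be a supporting form at $u$. By Lemma~\ref{lem:lens},
\[
0\le g(v)-p_u(v)\le C2^{-k}\mu'E,\qquad g(v)\le C2^{-k}ht,\qquad|W(v,E)|\le C\nu_i|W|.
\]
Hence $\Theta(v,E)\le C(2^{-k}h)^{1/2-\beta}\nu_i^\eta\,\Theta(x,E)$. Since $\frac12-\beta\ge\frac25$, the hypothesis~\eqref{eq:H} shows that $|\xi|>2^{-k/5}\mu'E$ on this link with probability at most $\exp(1-cX2^{k/5+i\eta})$.

As $(a,b)$ varies, at most $C(2^{i+k}/\mu\nu)^{2d}$ links occur for each $(i,k)$. Because $X\ge C/\eta$, the sum of the probabilities over all links is at most $C(\mu\nu)^{-2d}e^{-cX}$.

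Suppose that no link fails. The points $q_{\pm2^{-k_0}}$ are within distance $C\Lambda$ of $a$, and the points $q_{1\pm2^{-k_0}}$ are within distance $C\Lambda$ of $b$. These gaps cost at most $C\Lambda^2\le\mu'E$. Following the middle sequence gives $\theta(a,b)\le p_u(u)+C\mu'E$. Similarly,
\[
\theta(q_{-1/2},a)\le p_u(a-q_{-1/2})+C\mu'E,\qquad\theta(b,q_{3/2})\le p_u(q_{3/2}-b)+C\mu'E.
\]
On the other hand, $\theta(q_{-1/2},q_{3/2})\ge p_u(q_{3/2}-q_{-1/2})-\mu'E$. The triangle inequality now gives $\theta(a,b)\ge p_u(u)-C\mu'E$. Since $p_u(u)=g(u)$, we are done.
\end{proof}

Thin lenses therefore carry little noise. This implies that the noise is uniformly continuous in the norm of $W$.

\begin{lem}\label{lem:cont}
If $s\ge C/\eta$ and $\mu\le\frac12$, then the following hold outside an event of probability $Ce^{-cs}$.
\begin{enumerate}
\item[(a)] For $(a,b)\in\cP_\lambda$, every geodesic from $a$ to $b$ lies in $R(a,b,E/2)$. All increments of geodesics from $0$ to $x$ lie in $U$.
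\item[(b)] If $(a,b),(a',b')\in\cP_\lambda$ and $a-a',\,b-b'\in\mu^{4/\eta}W$, then $|\xi(a,b)-\xi(a',b')|\le C\mu E$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\nu:=\mu^{2/\eta}$. We apply Lemma~\ref{lem:chain} twice, with $h=1$ and a larger value of $\lambda$. Outside an event of probability $Ce^{-cs}+C\mu^{-C/\eta}e^{-cs/\mu}\le Ce^{-cs}$, all pairs in $\cP_{C\lambda}$ have $|\xi|\le E/8$, and those with $r\le\nu$ have $|\xi|\le\mu E$.

The first claim in (a) follows from Lemma~\ref{lem:lens}(c), and it holds for all the pairs used below. If $a$ precedes $b$ on a geodesic from $0$ to $x$, then $x-a\in R(0,x,E/2)$ and $b-a\in R(0,x-a,E/2)$. So $b-a\in U$.

For (b), we first show that, if $u=b-a$ has $r(u)\ge\nu/4$ and $z\in\frac14\mu\nu W$, then
\begin{equation}\label{eq:oneside}
\xi(a+z,b)\le\xi(a,b)+C\mu E.
\end{equation}
Since $r(0)\le C\Lambda^2E/t<\nu/4$, a geodesic from $a$ to $b$ contains a point $q$ such that $v:=q-a$ has $r(v)=\nu/4$. We have $\theta(a+z,b)-\theta(a,b)\le\theta(a+z,q)-\theta(a,q)$, and therefore
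\[
\xi(a+z,b)-\xi(a,b)\le\xi(a+z,q)-\xi(a,q)+[D(v-z)-D(v)]-[D(u-z)-D(u)].
\]
By Lemma~\ref{lem:lens}(b), $r(v-z)\le\nu/2$, so both values of $\xi$ on the right are at most $\mu E$ in absolute value. On $v+W(v,E)$, the convex function $D$ lies between $0$ and $2D(v)+E\le CE$. As $z\in\mu W(v,E)$, this gives $|D(v-z)-D(v)|\le C\mu E$. The same holds for $u$, which proves~\eqref{eq:oneside}. The bound for moving $b$ is symmetric.

Now take two pairs as in (b). If both have $r\le\nu$, there is nothing to prove. Otherwise, say $r(b-a)>\nu$. Then $r(b-a')$ and $r(b'-a')$ are at least $\nu/4$, by Lemma~\ref{lem:lens}(b). We can thus move one endpoint at a time, in either direction, using~\eqref{eq:oneside}.
\end{proof}

\subsection{Typical fluctuations}
Call $x$ \emph{degenerate} if $\sigma(x)\ge g(x)^{17/20}$. For such $x$, Lemma~\ref{lem:crude} (or, when $g(x)\le C(\eta)\Lambda^C$, the deterministic bound on $\xi$ and~\eqref{eq:floor}) gives
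\begin{equation}\label{eq:degenerate}
\P\big[|\xi(0,u)|>\tfrac12\eta^{20}\sigma(x)\big]\le\exp(-\eta^{-9})\qquad\text{for }u=x\text{ and }u=x/2.
\end{equation}
If $x$ is not degenerate, then $(x,E)$ is admissible for all $E$ as in~\eqref{eq:sigma}.

\begin{prop}\label{prop:typical}
For every $x$, we have $\P[|\xi(0,x)-m(x)|>\eta^{20}\sigma(x)]\le\exp(-\eta^{-9})$.
\end{prop}
\begin{proof}
By~\eqref{eq:degenerate}, we may assume that $x$ is not degenerate.

\textit{Step 1: parameters.} Let $P:=\exp(\eta^{-2})$, let $M$ be the least power of $3$ above $\log^{C_0}P$, and let
\[
K:=\lceil\eta^{-1/4}\rceil,\qquad N:=M^K\le\exp(\eta^{-1/3}),\qquad\rho:=N^{-12/\eta}.
\]
For small $\eta$, we have $N^\beta\le2$ and $P\ge C\rho^{-2}$. Choose $E$ so that $s=\eta^{-10}\sqrt N$, and put $E_1:=E/2N$.

Apply Lemma~\ref{lem:cont} with $\mu=N^{-3}$, and Lemma~\ref{lem:chain} with $\mu=1/8N$, $h=4/N$ and $\nu=1$. In the latter, $X\ge c\eta^{-10}$. Using Lemma~\ref{lem:lens}(c), we obtain an event $\Omega$ with $\P[\Omega^c]\le\exp(-c\eta^{-10})$ on which:
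\begin{itemize}
\item all increments of geodesics from $0$ to $x$ lie in $U$;
\item $\xi$ changes by at most $CE_1/N^2$ between pairs in $\cP_4$ whose endpoints differ by elements of $\rho W$;
\item pairs $(a,b)\in\cP_4$ with $g(b-a)\le4t/N$ have $|\xi(a,b)|\le E_1/4$, and their geodesics lie in $R(a,b,E_1)$.
\end{itemize}

\textit{Step 2: a lattice.} Choose a linear form $\widetilde p$ with coefficients in $\lceil C\Lambda\rceil^{-1}\Z$ such that $|\widetilde p-p|\le g/2$. Then
\begin{equation}\label{eq:forward}
\widetilde p\ge g/2-D\qquad\text{and}\qquad t/2\le\widetilde p(x)\le3t/2.
\end{equation}
Every point of $H:=\ker\widetilde p$ is within distance $C\Lambda^2$ of $H\cap\Z^d$. Take an Auerbach basis of $H$ for the norm $\|\cdot\|_W$, multiply it by $\rho^2$, and round its vectors into $H\cap\Z^d$. The rounding errors have norm at most $C\Lambda^3/E$, which is negligible. We get a lattice $\Gamma\subseteq H\cap\Z^d$, identified with $\Z^{d-1}$, on which $\|y\|_W$ is comparable to $\rho^2|y|$. Every point of $H$ is within $C\rho^2W$ of $\Gamma$.

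\textit{Step 3: a directed model.} Let $\overline x:=x/N$. For $y\in\Gamma$, set
\[
L(y):=\begin{cases}D(\overline x+y)/E_1&\text{if }\overline x+y\in5U,\\P(1+|y|)&\text{otherwise.}\end{cases}
\]
A step $(y,z)$ at time $j$ represents the pair $a=(j-1)\overline x+y$, $b=j\overline x+z$. Let $u:=b-a$. If $u\notin U$, put $\omega_j(y,z):=0$. If $u\in U$, then $g(u)\le4t/N$ by~\eqref{eq:forward}. In this case, shorten the pair to $a^*:=a+\rho^2u$ and $b^*:=b-\rho^2u$, and let
\[
R^*:=R(a^*,b^*,E_1)\subseteq R(a,b,E_1).
\]
Define $\omega_j(y,z)$ to be the element of $[-1,1]\cap N^{-2}\Z$ nearest to $E_1^{-1}(\theta_{R^*}(a^*,b^*)-g(b^*-a^*))$, breaking ties downward. On $\Omega$, if $u\in U$ and $a\in3W$, then
\begin{equation}\label{eq:close}
|E_1\omega_j(y,z)-\xi(a,b)|\le CE_1/N^2.
\end{equation}

We check the hypotheses of Section~\ref{sec:directed}. For $q\in R^*$ we have $D(q-a^*)+D(b^*-q)\le2E$. So~\eqref{eq:forward} gives $\widetilde p(a^*)-2E\le\widetilde p(q)\le\widetilde p(b^*)+2E$. Since $\rho^2t/N$ is much larger than $E$ and $\Lambda$, the lens $R^*$ lies in the slab between $(j-1)\overline x+H$ and $j\overline x+H$, at distance at least $1$ from both faces. Hence the arrays $\omega_j$ are independent.

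Condition (D1) holds because $0\le L(y)\le10N$ and $|y|\le C\rho^{-2}$ when $\overline x+y\in5U$.

The law of $\omega_j$ is $\Gamma$-invariant, so it suffices to check (D2) for $y=0$. There it follows from~\eqref{eq:close}, the continuity of $\xi$ on $\Omega$, and $\P[\Omega^c]\le\exp(-\eta^{-6})=\exp(-\log^3P)$.

For (D3), we can ignore steps with $u\notin U$. Suppose two other steps have lenses containing points $q,q'$ with $|q-q'|\le1$. Then
\[
b'-a=(q-a)+(q'-q)+(b'-q')\in2U+U+2U=5U,
\]
and likewise $b-a'\in5U$. By the triangle inequality,
\[
D(b'-a)+D(b-a')\le D(b-a)+D(b'-a')+2E_1+2\Lambda.
\]
So these steps are not separated. Separated steps thus have lenses at distance at least $1$, and (D3) follows.

\textit{Step 4: comparison.} Let $F:=G_{[1,N]}(0,0)$. We claim that $|E_1F-\xi(0,x)|\le E_1$ on $\Omega$. For points $0=a_0,\dots,a_N=x$ with steps $u_j:=a_j-a_{j-1}$, we have
\begin{equation}\label{eq:skeleton}
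\xi(0,x)\le\sum_j\big(D(u_j)+\xi(a_{j-1},a_j)\big),
\end{equation}
with equality if the points lie in order on a geodesic.

Since $L(0)=0$, an optimal path for $F$ has $\sum_jL\le2N<P$. So the points which it represents satisfy $\sum_jD(u_j)\le2NE_1=E$. By subadditivity of $D$, all the $u_j$ and $a_j$ lie in $U$. Now~\eqref{eq:close} and~\eqref{eq:skeleton} give $\xi(0,x)\le E_1F+E_1$.

Conversely, for $0<j<N$, let $a_j=j\overline x+y_j$ be the first point of a geodesic from $0$ to $x$ on the plane $j\overline x+H$, and let $y_0=y_N=0$. Then $u_j\in U$ and $\|y_j\|_W\le4$. Rounding $y_j$ directly could be expensive, since $D$ may be very steep, so we first contract toward the straight line. Let $\rho':=\rho/10$, and choose $y_j'\in\Gamma$ within $C\rho^2W$ of $(1-\rho')y_j$, with $y_0'=y_N'=0$. Then $y_j'-y_j\in\rho W$, and the new steps are
\[
u_j'=(1-\rho')u_j+\rho'(\overline x+w_j),\qquad w_j\in C\rho W\subseteq W(\overline x,E).
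\]
By Lemma~\ref{lem:lens}, $\overline x+w_j\in R(0,2\overline x,E)\subseteq U$. By convexity, $u_j'\in U$ and $D(u_j')\le D(u_j)+\rho'E$. Using~\eqref{eq:close}, the continuity of $\xi$, and equality in~\eqref{eq:skeleton}, we get $E_1F\le\xi(0,x)+E_1$.

\textit{Step 5: conclusion.} By~\eqref{eq:sigma}, $E_1\sqrt N\le\eta^{-10}\sigma(x)$. Apply Theorem~\ref{thm:directed} with $v=\eta^{-10}$. Outside an event of probability $\exp(-\eta^{-9})$,
\[
|\xi(0,x)-E_1\E F|\le\left(\eta^{-20}(1-\delta_0)^{K/2}+\eta^{-10}N^{-1/2}\right)\sigma(x)\le\tfrac12\eta^{20}\sigma(x),
\]
because $K\ge\eta^{-1/4}$ and $\eta$ is small. The median obeys the same bound, and the proposition follows.
\end{proof}

\subsection{Large deviations}
Far in the tail, independence of a fixed number of slabs is enough.

\begin{prop}\label{prop:far}
If $s:=E/\Theta(x,E)\ge\eta^{-8}$, then $\P[|\xi(0,x)|>E]\le e^{-2s}$.
\end{prop}
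\begin{proof}
Let $t:=g(x)$. If $E\ge t^{4/5}$, the claim follows from~\eqref{eq:floor} together with Lemma~\ref{lem:crude} or, for $t\le C\Lambda^C$, the deterministic bound on $\xi$.

Otherwise, let $E':=C_2E$ for a large $C_2=C_2(d)$. The pair $(x,E')$ is admissible, and $E'/\Theta(x,E')\ge C_2^{1/2}s$. We use the notation $U,p,D$ for this pair. If $C_2$ is large, the event $\Omega$ of Lemma~\ref{lem:cont}(a) has $\P[\Omega^c]\le e^{-12s}$.

For an integer $N=N(d)$ to be chosen, let $H_j:=\{p=jt/N\}$. Let $Y_j$ be the supremum of
\[
|\theta_{R(a,b,E')}(a,b)-g(b-a)|
\]
over $a\in H_{j-1}\cap U$ and $b\in H_j$ with $b-a\in U$. On $\Omega$, we have $|\xi(0,x)|\le\sum_jY_j$. This follows from~\eqref{eq:skeleton}, applied to the straight line for the upper bound and to a geodesic for the lower bound.

The lenses which define $Y_j$ lie in $\{(j-1)t/N-2E'\le p\le jt/N+2E'\}$. So the $Y_j$ with even index are independent, as are those with odd index. The pairs involved have $g(b-a)\le2t/N$. For $1/4N\le\mu\le1$, Lemma~\ref{lem:chain} with $h=1/N$ gives
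\[
\P[Y_j\ge\mu E]\le\P[\Omega^c]+C_N\exp(-c\mu sN^{2/5})\le C_Ne^{-12\mu s},
\]
provided $N$ is large.

If $\sum_jY_j>E$, then one of the two parity classes contributes more than $E/2$. For that class, there are multiples $\mu_j\in[0,1]$ of $1/4N$ with $Y_j\ge\mu_jE$ and $\sum_j\mu_j\ge\frac14$. A union bound over the $\mu_j$ gives $\P[|\xi(0,x)|>E]\le C_Ne^{-3s}$. This is at most $e^{-2s}$ when $\eta$ is small.
\end{proof}

\section{Nonrandom scaling bias}\label{sec:bias}
We continue to assume $\mathsf H(A)$. It remains to locate the median.

\begin{prop}\label{prop:bias}
For every $x$, we have $|m(x)|\le C\eta\,\sigma(x)$.
\end{prop}
\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:doubling}
|m(x)-2m(x/2)|\le C\eta\,\sigma(x)\qquad\text{for all }x.
\end{equation}
Indeed, $2^{-k}m(2^kx)\to0$ and $\sigma(2^kx)\le2^{9k/10}\sigma(x)$, so we can sum~\eqref{eq:doubling} over the scales $2^kx$.

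For degenerate $x$, the bound~\eqref{eq:doubling} follows from~\eqref{eq:degenerate}. Otherwise, choose $E$ with $s=\eta^{-3}$, and apply Lemma~\ref{lem:cont} with $\mu=\eta^4$ and $\lambda=4(d+1)$. Take a net $\mathcal N\subseteq U$ of $U$, and a net $\mathcal N'\subseteq\Z^d\cap\lambda W$ of $(d+1)U$. We can give both mesh $\frac12\mu^{4/\eta}$ in the norm of $W$, using at most $\exp(\eta^{-2})$ points.

For $u\in U$ we have $\Theta(u,E)\le C\Theta(x,E)\le E$, so $\sigma(u)\le E$. By Proposition~\ref{prop:typical} and translation invariance, with probability at least $\frac9{10}$ we have
\[
|\xi(a,a+u)-m(u)|\le\eta^{20}E
\]
for all $a\in\mathcal N'\cup\{0\}$ and $u\in\mathcal N\cup\{x,x/2\}$. On the intersection with the event of Lemma~\ref{lem:cont}, which has positive probability, the hypothesis of Lemma~\ref{lem:double} holds with $\Delta=C\eta^4E$. Hence $|m(x)-2m(x/2)|\le C\eta^4E\le C\eta\,\sigma(x)$, by~\eqref{eq:sigma}.
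\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We first prove~\eqref{eq:step}. With $s=E/\Theta(x,E)$, we must show that $\P[|\xi(0,x)|>E]\le e^{1-2s}$. This is trivial for $s\le\frac12$, and it is Proposition~\ref{prop:far} for $s\ge\eta^{-8}$. In between, \eqref{eq:growth} gives $E\ge\sigma(x)/3$. So Propositions~\ref{prop:typical} and~\ref{prop:bias} bound the probability by $\exp(-\eta^{-9})\le e^{-2s}$.

Now fix $\eta=\eta(d)$. Iterating~\eqref{eq:step} gives $\mathsf H(A_0)$ for every $\kappa$, and we let $\kappa\to0$. In~\eqref{eq:H}, only the values $E\le\Lambda^2(1+g(u))$ matter, where $u=b-a$. For these, $|W(u,E)|\le(C\Lambda^3(1+g(u)))^d$, so
\[
\Theta(u,E)\le C\Lambda^C(1+|u|)^{1/2-d\eta}.
\]
The theorem follows with $\alpha:=d\eta/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fpp}]
Draw the lattice in $\R^d$ with edges of length $\frac13$. Allow a path to move along each edge at any speed up to the one at which crossing it takes time equal to its weight. Also allow it to move anywhere at speeds up to a small constant. If that constant is small enough, leaving the grid never saves time between two points of the grid. So $\theta$ agrees with $T$ on vertices. The three facts listed in Section~\ref{sec:crude} hold, and Theorem~\ref{thm:rate} applies.
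\end{proof}

\section{Homogenization}\label{sec:homog}
Assume the hypotheses of Theorem~\ref{thm:main}, and take $\Lambda$ from Proposition~\ref{prop:wait}. Let $\mathcal S:=\{g\le1\}$. This is a convex body with $B_{1/\Lambda}\subseteq\mathcal S\subseteq\overline{B_\Lambda}$.

\subsection{The reachable set}
We write $\dist_H$ for Hausdorff distance.

\begin{prop}\label{prop:shape}
There is a random variable $T_0\ge1$ with $\E[\exp(T_0^\alpha)]\le C$ such that
\[
\dist_H(\cR_t(x),x+t\mathcal S)\le C\Lambda^CT^{1/2-\alpha}\qquad\text{whenever }T\ge T_0\text{ and }t,|x|\le T.
\]
\end{prop}
\begin{proof}
For an integer $n\ge1$, let $\Delta_n$ be the supremum of $|\xi(a,b)|$ over $a,b\in B_{3\Lambda n}$. Theorem~\ref{thm:rate} with $v=C\Lambda n^{2\alpha}$, and a union bound over lattice points, give
\[
\P[\Delta_n>C\Lambda^Cn^{1/2-\alpha}]\le\exp(-n^{2\alpha}).
\]
Let $T_0$ be the least positive integer from which on none of these events occurs. It has the stated moment.

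Let $n:=\lceil T\rceil$ and $t,|x|\le T$. Then $\cR_t(x)\subseteq x+(t+\Delta_n)\mathcal S$. Conversely, if $g(y-x)\le t-\Delta_n-\Lambda$, then $\theta(x,y)\le t-\Lambda$. By Proposition~\ref{prop:wait}, the remaining time can be spent on a loop at $y$, so $y\in\cR_t(x)$. If $t\le\Delta_n+\Lambda$, both sets lie within $\Lambda t$ of $x$. In all cases, the Hausdorff distance is at most $2\Lambda(\Delta_n+\Lambda)$.
\end{proof}

\subsection{Solutions of the G equation}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\overline H(p):=\max_{v\in\mathcal S}p\cdot v$. By the Hopf--Lax formula, the solution of~\eqref{eq:eff} is $\overline u(t,x)=\max_{x+t\mathcal S}u_0$. Compare this with~\eqref{eq:control}, and apply Proposition~\ref{prop:shape} with $T/\varepsilon\ge T_0$ in place of $T$. For $t,|x|\le T$, we obtain
\[
|u^\varepsilon(t,x)-\overline u(t,x)|\le\varepsilon\Lip(u_0)\dist_H\left(\cR_{t/\varepsilon}(x/\varepsilon),\frac{x+t\mathcal S}\varepsilon\right)\le C\Lambda^C\Lip(u_0)\,\varepsilon^{1/2+\alpha}T^{1/2-\alpha}.\qedhere
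\]
\end{proof}

\end{document}
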